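# Sharp compactness criteria for the Witten Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** W.-X. Li proved a maximal estimate for the Witten Laplacian $\Delta_V$, and compactness of its resolvent, under a condition on the eigenvalues of the Hessian of $V$. For a larger class of potentials, we replace that condition by one that is necessary and sufficient for the estimate. We then go beyond maximal estimates. For every polynomial $V$ that is bounded below we prove
$$\inf\sigma_{\rm ess}(\Delta_V)=\liminf_{|x|\to\infty}|\nabla V(x)|^2,$$
so the resolvent is compact if and only if $|\nabla V|\to\infty$. We also characterize compactness for all polynomials in two variables. As a by-product, we disprove the Helffer–Nier conjecture on the Fokker–Planck operator.

## 1. Introduction

For real $V\in C^2(\mathbb R^n)$ put $d_Vu=\nabla u+u\nabla V$. The Witten Laplacian $\Delta_V=-\Delta+|\nabla V|^2-\Delta V$ is the self-adjoint operator of the closure of the form $\|d_Vu\|^2$ on $C_c^\infty$. Here $\|\cdot\|$ is the norm of $L^2(dx)$, and we write $\langle x\rangle=(1+|x|^2)^{1/2}$. If $u=ge^{-V}$, then $d_Vu=e^{-V}\nabla g$.

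Persson's formula (see [1, Ch. 3]) states that
$$\Sigma(V):=\inf\sigma_{\rm ess}(\Delta_V)=\lim_{r\to\infty}\ \inf_{0\ne u\in C_c^\infty(|x|>r)}\frac{\|d_Vu\|^2}{\|u\|^2}.\tag{1.1}$$
The resolvent is compact if and only if $\Sigma(V)=\infty$. Test functions may be taken real, and compactly supported Lipschitz functions are admissible.

Fix $k\ge2$. With Euclidean norms on tensors, set
$$f_V=\sum_{j=1}^k|D^jV|^{1/j},\qquad V_x(y)=V\Big(x+\frac y{f_V(x)}\Big)-V(x).$$
Let $\mathcal P$ be the compact set of polynomials $q$ of degree at most $k$ with $q(0)=0$ and $f_q(0)=1$. The Taylor polynomial $P_x$ of $V_x$ of order $k$ at $0$ lies in $\mathcal P$. For $S\subset\mathbb R^n$, let $\mathcal L(V,S)$ be the set of limit points of $P_x$ as $|x|\to\infty$ in $S$, and put $\mathcal L(V)=\mathcal L(V,\mathbb R^n)$. These are the *limiting polynomials*. For a symmetric matrix, $\mathrm{Tr}_+$ and $\mathrm{Tr}_-$ denote the sums of the absolute values of its positive and negative eigenvalues.

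### Previous results

The classical sufficient condition for compactness is $t|\nabla V|^2-\Delta V\to+\infty$ for some $t\in(0,2)$.

Helffer and Nier [9, Theorem 10.16] used the nilpotent group methods of Helffer and Nourrigat [10] to treat polynomials. They proved compactness when $f_V\to\infty$ and no nonzero polynomial in the canonical set of limits of $V$ at infinity has a local minimum. They also treated special classes, such as homogeneous and polyhomogeneous potentials.

Li [12, Theorem 1.2] treated non-polynomial potentials. He assumed that $f_V\to\infty$ and that, for some $\delta>0$, one has $|D^{k+1}V|\le C(1+f_V)^{k+1-\delta}$ and
$$\mathrm{Tr}_+D^2V\le C\Big(\mathrm{Tr}_-D^2V+|\nabla V|^2+\sum_{j=2}^k|D^jV|^{(2-\delta)/j}+1\Big).\tag{1.2}$$
His conclusion is, for every $\tau>0$, the maximal estimate
$$\|f_{\tau V}u\|^2\le C_\tau\|d_{\tau V}u\|^2+C'_\tau\|u\|^2,\qquad u\in C_c^\infty,\tag{1.3}$$
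and hence compactness. The dependence of the constants on $\tau$ is discussed in Remark 2.3. Li asked for the sharpest possible form of (1.2).

### New results

Consider the following weakening of Li's first two hypotheses:
$$V\in C^{k+1},\qquad f_V\to\infty\quad\text{and}\quad|D^{k+1}V|=o(f_V^{k+1})\quad\text{as }|x|\to\infty.\tag{F}$$

**Theorem A.** *Assume (F). The following are equivalent.*

1. *The estimate (1.3) holds for some $\tau>0$.*
2. *The estimate (1.3) holds for every $\tau>0$.*
3. *No $q\in\mathcal L(V)$ is bounded below.*

*These conditions imply that $\Delta_{\tau V}$ has compact resolvent for every $\tau>0$. They hold if, for some $\Lambda\ge1$,*
$$\mathrm{Tr}_+D^2V\le\Lambda\big(\mathrm{Tr}_-D^2V+f_V|\nabla V|\big)+o(f_V^2),\tag{1.4}$$
*and in that case $C_\tau$ can be chosen independent of $\tau\ge1$.*

Since (1.2) implies (1.4), all of Li's potentials are covered. Limiting polynomials are now allowed to have local minima. For polynomial $V$, the equivalence is in the spirit of the representation-theoretic criterion of [10]. Our proof does not use that theory.

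Compactness often holds when (1.3) fails, and the next theorem, our main result, reaches such potentials. *Subanalytic* always means globally subanalytic. All polynomials and all semialgebraic functions are subanalytic.

**Theorem B.** *Let $V\in C^2(\mathbb R^n)$ be subanalytic.*

1. *There is $C$ such that, for all $\tau>0$ and $u\in C_c^\infty$,*
$$\tau\|\langle x\rangle^{-1}Vu\|\le C\|d_{\tau V}u\|+C(1+\tau)\|\langle x\rangle^{-1}u\|.\tag{1.5}$$
2. *If $V$ is bounded below, then for every $\tau>0$*
$$\Sigma(\tau V)=\tau^2\ell^2,\qquad\text{where}\quad\ell:=\liminf_{|x|\to\infty}\frac{V(x)}{|x|}=\liminf_{|x|\to\infty}|\nabla V(x)|\in[0,\infty].$$
*In particular, $\Delta_{\tau V}$ has compact resolvent if and only if $|\nabla V|\to\infty$.*
3. *If $e^{-2\tau V}$ is integrable, the associated probability measure satisfies a Poincaré inequality if and only if $\liminf_{|x|\to\infty}V(x)/|x|>0$.*

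No hypothesis on second derivatives appears. For instance, $V=|x|^2+Q^2$ gives a compact resolvent for *every* polynomial $Q$. For $Q=x_1^2x_2-1$, the polynomial $y_2^2/2$ is a limit along $\{Q=0\}$ as $x_1\to\infty$. So (1.2), (1.3) and the Helffer–Nier condition all fail for this potential, as does the classical condition. For Rosenbrock's function $V=(1-x_1)^2+100(x_2-x_1^2)^2$, Theorem B gives $\Sigma(\tau V)=\tau^2$.

For polynomials of arbitrary sign, only the sets $S_M=\{|V|\le M\langle x\rangle\}$ need to be examined.

**Theorem C.** *Let $V$ be a polynomial of degree at most $k$. Consider the condition*
$$f_V\to\infty,\ \text{ and for every }M>0\text{ no }q\in\mathcal L(V,S_M)\text{ is bounded below.}\tag{C}$$
*If (C) holds, then $\Delta_{\tau V}$ has compact resolvent for every $\tau>0$. Conversely, if $n=2$ or $V$ is bounded below, then compactness for one $\tau>0$ implies (C).*

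For $n\ge3$ and $V$ unbounded below, we obtain only a sufficient condition. Example 5.2 shows that in this case even $|\nabla V|\to\infty$ does not imply compactness.

Finally, consider the Fokker–Planck operator
$$K_V=v\cdot\nabla_x-\nabla V\cdot\nabla_v-\Delta_v+\tfrac14|v|^2-\tfrac n2\quad\text{on }L^2(\mathbb R^{2n}).$$
Helffer and Nier [9, Conjecture 1.2] conjectured that $K_V$ has compact resolvent if and only if $\Delta_{V/2}$ does. They proved the "only if" part. See [3, 13] for partial converses and [2] for a recent account.

**Proposition D.** *Let $V=s^2+s^3$ on $\mathbb R^2$, where $s=(1+x_1^2)x_2$. Then $\Delta_{\tau V}$ has compact resolvent for every $\tau>0$, but $K_V$ does not.*

We use standard facts about subanalytic sets [6]: curve selection, definable choice, and polynomial growth of continuous subanalytic functions. We also use that a subanalytic function of one variable is given near $+\infty$ by a convergent Puiseux series. The preparation theorem, our other geometric input, is stated in Section 3.

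## 2. Proof of Theorem A

Assume (F) and write $f=f_V$. Note that $f_{V_x}(y)=f(x+y/f(x))/f(x)$.

Condition (F) also holds for $\tau V$, and $\mathcal L(\tau V,S)$ consists of the polynomials $\tau q(\cdot/f_{\tau q}(0))$ with $q\in\mathcal L(V,S)$. Hence condition 3 of Theorem A and condition (C) are invariant under $V\mapsto\tau V$.

There is $A=A(n,k)\geq 1$ such that
$$A^{-1}\langle y\rangle^{-1}\le f_q(y)\le A\langle y\rangle^k\qquad(q\in\mathcal P).\tag{2.1}$$
The upper bound is clear. For the lower bound we may suppose $f_q(y)\langle y\rangle\le1$. Taylor expansion at $y$ then gives $|D^jq(0)|\le Cf_q(y)^j$, so $1=f_q(0)\le Cf_q(y)$.

**Lemma 2.1.** *For every $R$, $\|V_x-P_x\|_{C^k(\overline B_R)}\to0$ as $|x|\to\infty$.*

*Proof.* Put $M=1+A\langle R\rangle^k$. Let $\rho\le R$ be the largest radius such that $f_{V_x}\le M$ on $\overline B_\rho$. On that ball, (F) gives $|D^{k+1}V_x|\le o(1)M^{k+1}$. By Taylor's formula, $\|V_x-P_x\|_{C^k(\overline B_\rho)}=o(1)$. By (2.1), $f_{V_x}<M$ on $\overline B_\rho$ when $|x|$ is large, which forces $\rho=R$. ∎

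Consequently, given $R$, for all large $|x|$ and all $z=x+y/f(x)$ with $|y|\le R$,
$$\frac1{2A\langle y\rangle}\le\frac{f(z)}{f(x)}\le2A\langle y\rangle^k,\qquad|V(z)-V(x)|\le C_R.\tag{2.2}$$
Here and below, $C_R$ depends only on $n,k,R$.

**Proposition 2.2.** *Let $\mathcal K\subset\mathcal P$ be compact, with no member bounded below. Let $S$ be an unbounded Borel set with $\mathcal L(V,S)\subset\mathcal K$, and put $S^r=S\cap\{|x|>r\}$. Then for $\sigma\in\{0,1\}$, all large $r$ and all $u\in C_c^\infty(\mathbb R^n)$,*
$$\int_{S^r}f^{2\sigma}u^2\le C_{\mathcal K}\Big(\inf_{S^r}f\Big)^{2\sigma-2}\|d_Vu\|^2+\frac12\|f^\sigma u\|^2.$$
*The constant $C_{\mathcal K}$ depends only on $n,k,\mathcal K$.*

*Proof.* Put $N=n+2+(k+1)(n+1)$. For an $R$ to be chosen, define
$$\kappa(x,z)=f(x)^n\langle y\rangle^{-N}\mathbf 1_{|y|\le R},\qquad y=f(x)(z-x).$$
Let $r$ be so large that (2.2) holds for $|x|>r$. Where $\kappa\ne0$, we then have $f(x)\le2A\langle y\rangle f(z)$ and $\langle f(z)(z-x)\rangle\le2A\langle y\rangle^{k+1}$. Therefore
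$$f(x)^{2\sigma}\kappa(x,z)\le Cf(z)^{2\sigma+n}\langle f(z)(z-x)\rangle^{-n-1},$$
and
$$\int_{S^r}f(x)^{2\sigma}\kappa(x,z)\,dx\le C_0f(z)^{2\sigma}.\tag{2.3}$$
The constant $C_0=C_0(n,k)$ does not depend on $R$.

Let $q\in\mathcal K$. The function $\rho\mapsto\min_{\overline B_\rho}q$ is semialgebraic and tends to $-\infty$. So it is at most $-\rho^c$ for some $c>0$ and all large $\rho$. On the ball of radius $\rho^{-k}$ around a minimizer, $q$ varies by $O(1)$. Hence $\int\langle y\rangle^{-N}e^{-2q}dy=\infty$.

By compactness we can fix $R$ such that $\int_{B_R}\langle y\rangle^{-N}e^{-2q}dy>4C_0+1$ for every $q\in\mathcal K$. By Lemma 2.1, for $r$ large and $x\in S^r$,
$$\int\kappa(x,z)e^{-2(V(z)-V(x))}dz=\int_{B_R}\langle y\rangle^{-N}e^{-2V_x(y)}dy\ge4C_0.$$
Writing $u=ge^{-V}$, we obtain
$$4C_0u(x)^2\le2\int\kappa(x,z)u(z)^2dz+2\int\kappa(x,z)|g(x)-g(z)|^2e^{-2V(z)}dz.$$
Multiply by $f(x)^{2\sigma}$ and integrate over $S^r$. By (2.3), the first term contributes at most $2C_0\|f^\sigma u\|^2$.

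In the second term put $h=z-x$ and $w=x+\theta h$, where $0\le\theta\le1$. Then
$$|g(x)-g(z)|^2\le R^2f(x)^{-2}\int_0^1|\nabla g(w)|^2d\theta.$$
By (2.2),
$$\kappa(x,z)e^{-2V(z)}\le C_Rf(w)^n\mathbf 1_{|h|\le C_R/f(w)}\,e^{-2V(w)}.$$
For fixed $\theta$, the map $(x,h)\mapsto(w,h)$ preserves volume. Integrating first in $h$, we see that the second term contributes at most $C_R(\inf_{S^r}f)^{2\sigma-2}\int|\nabla g|^2e^{-2V}$. Dividing by $4C_0$ finishes the proof. ∎

**Proof of Theorem A.** By the invariance noted above, it suffices to prove that condition 3 is equivalent to (1.3) with $\tau=1$.

Suppose condition 3 holds. Proposition 2.2, with $S=\mathbb R^n$, $\sigma=1$ and $\mathcal K=\mathcal L(V)$, gives
$$\|fu\|^2\le2C_{\mathcal K}\|d_Vu\|^2+2\max_{\overline B_r}f^2\,\|u\|^2.\tag{2.4}$$
Compactness follows from (1.1), since $f\to\infty$.

Conversely, assume (1.3) with $\tau=1$. Rescaling gives
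$$\|f_{V_x}u\|^2\le C\|d_{V_x}u\|^2+C'f(x)^{-2}\|u\|^2.$$
By Lemma 2.1, $\|f_qu\|^2\le C\|d_qu\|^2$ for every $q\in\mathcal L(V)$. Also $\inf f_q>0$, since some derivative of $q$ is a nonzero constant. Test with $e^{-q}$ times a cutoff at scale $\rho$. The function $m(\rho)=\int_{B_\rho}e^{-2q}$ then satisfies $m(\rho)\le C\rho^{-2}m(2\rho)$, so $m(2\rho)\ge2^{n+1}m(\rho)$ for large $\rho$. If $q$ were bounded below we would have $m(\rho)=O(\rho^n)$, a contradiction.

It remains to treat (1.4). As in [12], we use the maximum principle. Let $\mathcal K_\Lambda$ be the set of $q\in\mathcal P$ such that
$$\mathrm{Tr}_+D^2q\le\Lambda(\mathrm{Tr}_-D^2q+f_q|\nabla q|)\quad\text{on }\mathbb R^n.$$
This set is compact and is stable under the rescalings $q\mapsto q_y$. It contains $\mathcal L(\tau V)$ for every $\tau\ge1$, by Lemma 2.1 and the inequality $f_V\le f_{\tau V}$.

Suppose $q\in\mathcal K_\Lambda$ is bounded below, and let $(y_j)$ be a minimizing sequence. A limit point $p\in\mathcal K_\Lambda$ of $(q_{y_j})$ satisfies $p\ge0=p(0)$. The defining inequality can be written $\sum a_{ij}\partial_i\partial_jp+b\cdot\nabla p\le0$, with $I\le(a_{ij})\le\Lambda I$ and $|b|\le\Lambda f_p$. Hopf's strong maximum principle [7, Theorem 3.5] gives $p\equiv0$, contradicting $f_p(0)=1$.

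So (2.4) applies to every $\tau V$, $\tau\ge1$, with the same set $\mathcal K_\Lambda$. ∎

**Remark 2.3.** In [12] the remainder constant $C'_\tau$ is stated to be independent of $\tau$. This cannot hold, as one sees by testing with cutoffs of $e^{-\tau V}$. For $V=|x|^2$ one needs $C'_\tau\ge\tau$.

For $V=x_1^4+x_1^6x_2^2+x_2^4$ and $\tau\to0$, one has $\tau\int x_1^6e^{-2\tau V}\gtrsim\tau^{-1/2}$ and $\int e^{-2\tau V}\lesssim\tau^{-1/3}$. So $C'_\tau\gtrsim\tau^{-1/6}$. Both potentials satisfy Li's hypotheses.

## 3. Proof of Theorem B

We write $e^{-2\tau V}dx$ as a marginal of an exponential measure on the epigraph of $V$. We then fill almost all of the epigraph, for large $|t|$, with curves along which the volume element changes slowly. This reduces the problem to a one-dimensional Hardy inequality.

### 3.1. A parametrization lemma

We use the preparation theorem of Parusiński [15] and Lion–Rolin [14], in the form stated in [5, Section 2].

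**Preparation theorem.** *Let $h_1,\dots,h_m$ be subanalytic functions of $(w,y)\in\mathbb R^d\times\mathbb R$. There is a finite partition of $\mathbb R^{d+1}$ into graphs of subanalytic functions of $w$ and bands*
$$\{(w,y):w\in B,\ a(w)<y<b(w)\}.$$
*Here $B$ and $a<b$ are subanalytic, except that one of $a\equiv-\infty$, $b\equiv+\infty$ is allowed. For each band there is a subanalytic function $\zeta$ on $B$, with $\zeta(w)\notin(a(w),b(w))$, such that on the band each $h_i$ has the form*
$$e_0(w)|y-\zeta(w)|^{r_0}\,U\big(e_1(w)|y-\zeta(w)|^{r_1},\dots,e_L(w)|y-\zeta(w)|^{r_L}\big).\tag{3.1}$$
*The $e_l$ are subanalytic and the $r_l$ are rational. The argument of $U$ stays in a compact set, near which $U$ is analytic and nonzero.*

Let $I=(T,\infty)$ with $T\ge1$. A *chart* is a smooth diffeomorphism $\Phi(t,\theta)=(t,\varphi(t,\theta))$ from $I\times(0,1)^n$ onto an open subset of $I\times\mathbb R^n$. Its Jacobian is $J=|\det\partial_\theta\varphi|$.

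Call a function $h$ on $I\times(0,1)^n$ *slow* if it is smooth and $|t\partial_th|\le C|h|$, with $C$ independent of $(t,\theta)$. The following functions are slow:

- products of slow functions;
- real powers of positive slow functions;
- sums of nonnegative slow functions;
- $U(\psi_1,\dots,\psi_L)$, if the $\psi_l$ are slow and $(\psi_1,\dots,\psi_L)$ stays in a compact set near which $U$ is smooth and nonzero.

For the last item, note that $|t\partial_tU(\psi)|\le C\sum|\psi_l|\le C'$, while $|U(\psi)|$ is bounded away from zero.

The next lemma is a relative of Hardt's triviality theorem [8]. It gives up continuity between charts and gains control of derivatives.

**Lemma 3.1.** *Let $h_1,\dots,h_m$ be subanalytic on $\mathbb R^{1+n}$. There are $T$ and finitely many charts, whose images are disjoint and cover $I\times\mathbb R^n$ up to a null set, such that $J$ and all $h_i\circ\Phi$ are slow for each chart.*

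*Proof.* We use induction on $n$. For $n=0$ the claim follows from Puiseux expansions.

For $n\ge1$, apply the preparation theorem with $w=(t,x_1,\dots,x_{n-1})$ and $y=x_n$. The graphs are null sets. After splitting the bases, each band satisfies either $\zeta\le a$ throughout or $\zeta\ge b$ throughout. We describe the first case, in which $a$ is finite. The second is its mirror image under $y\mapsto-y$.

For each band, collect the functions $\mathbf 1_B$, $a$, $a-\zeta$, all the $e_l$, and $b-a$ if $b$ is finite. Extend them by zero outside $B$. Apply the induction hypothesis to the union of these finite collections.

Let $\Phi'$ be one of the resulting charts, with Jacobian $J'$. Each $\mathbf 1_B\circ\Phi'$ is smooth, hence constant. For every band on which this constant is $1$, define $\Phi=(\Phi',y)$ by
$$y=a+\theta_n(b-a)\quad\text{if }b<\infty,\qquad y=a+\frac{\theta_n}{1-\theta_n}\quad\text{if }b=\infty,$$
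where functions of $w$ are composed with $\Phi'$. This is a chart onto the part of the band lying above the image of $\Phi'$. The charts so obtained have disjoint images of full total measure.

The Jacobian is $J'(b-a)$ or $J'(1-\theta_n)^{-2}$, so it is slow. The function $y-\zeta=(a-\zeta)+(y-a)$ is a sum of nonnegative slow functions, and it is positive. By (3.1) and the rules above, each $h_i\circ\Phi$ is slow. ∎

### 3.2. An inequality on the epigraph

Let $E=\{(t,x):t>V(x)\}$ and $d\mu=2\tau e^{-2\tau t}\mathbf 1_E\,dt\,dx$. Write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$. For a function $F$ of $x$ alone,
$$\|F\|_\mu=\|Fe^{-\tau V}\|,\qquad\|(t-V)F\|_\mu=\frac1{\sqrt2\,\tau}\|Fe^{-\tau V}\|.\tag{3.2}$$

**Lemma 3.2.** *Let $\omega\in\mathbb R^n$. There are constants $T,C\geq1$ and a measurable vector field $X=\partial_t+\xi(t,x)\cdot\nabla_x$ on $\{|t|>T\}$, all independent of $\tau$, such that*
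$$|\xi(t,x)-\omega|\le C\,|x/t-\omega|\tag{3.3}$$
*and the following holds. Let $T'>T$. Let $G(t,x)=O(|t|)$ be continuous, of class $C^1$ for $|t|>T'$, and zero when $|t|\le T'$ or $x$ is outside a compact set. Then*
$$(\tau-C/T')\|G\|_\mu\le\|XG\|_\mu.\tag{3.4}$$

*Proof.* Apply Lemma 3.1 to $t-V(x)$ and the functions $x_i-\omega_it$. Do the same for $t<-T$, after reflecting $t$. Put $\xi\circ\Phi=\partial_t\varphi$ on each chart, and $\xi=\omega$ on the remaining null set. Slowness of $\varphi_i-\omega_it$ gives (3.3).

By Gronwall's inequality, a slow function has constant sign (possibly zero) on each line $\theta=\mathrm{const}$. Applied to $t-V$, this shows that each curve $t\mapsto\Phi(t,\theta)$ lies either entirely in $E$ or entirely outside $E$.

On a curve in $E$, put $F=G\circ\Phi$ and $\varrho=Je^{-2\tau t}$. Since $J$ is slow, $-\partial_t\varrho\ge2(\tau-C/T')\varrho$ for $|t|\ge T'$.

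The function $F^2\varrho$ vanishes at $|t|=T'$. It tends to zero as $t\to+\infty$, because $J$ grows at most polynomially along the curve. It vanishes for $t$ near $-\infty$, because $t>V(x)$ on the curve and $V$ is bounded below on the $x$-support of $G$. Integration by parts therefore gives
$$(\tau-C/T')\int F^2\varrho\,dt\le\int|F\,\partial_tF|\,\varrho\,dt.$$
Now $\partial_tF=(XG)\circ\Phi$. Integrate in $\theta$, sum over the charts and apply the Cauchy–Schwarz inequality. Since $\|G\|_\mu<\infty$, we obtain (3.4). ∎

In the rest of this section, $u=ge^{-\tau V}$. By (3.2), $\|g\|_\mu=\|u\|$ and $\|\nabla g\|_\mu=\|d_{\tau V}u\|$.

### 3.3. Proof of (1.5)

Take $\omega=0$, $T'=2T+2C/\tau$ and $G=(|t|-T')_+\,g/\langle x\rangle$. Since $|\xi|\le C|x|/|t|$,
$$|XG|\le C|\nabla g|+(1+C)|g|/\langle x\rangle.$$
Thus (3.4) gives
$$\tfrac\tau2\|G\|_\mu\le C\|d_{\tau V}u\|+(1+C)\|\langle x\rangle^{-1}u\|.$$
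On $E$ we have $|V|\le(|t|-T')_++T'+(t-V)$. By (3.2),
$$\tau\|\langle x\rangle^{-1}Vu\|\le\tau\|G\|_\mu+(\tau T'+1)\|\langle x\rangle^{-1}u\|.$$
The last two inequalities prove (1.5). ∎

### 3.4. The bottom of the essential spectrum

Let $V$ be bounded below, and put $\ell=\liminf V(x)/|x|$.

**Lower bound.** We may assume $\ell>0$. Fix $0<\ell'<\ell$ and $\varepsilon>0$. Put $b=1/\ell'+\varepsilon$ and $D=\{|\omega|\le1/\ell'\}$.

By (3.3), every $\omega\in D$ has a bounded open neighbourhood such that the corresponding field satisfies $|\xi|\le b$ whenever $x/t$ lies in it. Cover $D$ by finitely many such neighbourhoods $O_i$, with fields $X_i$. Choose $\chi_i\in C_c^\infty(O_i)$ with $\sum\chi_i^2=1$ on $D$.

Let $u$ be supported in $\{|x|>r\}$, with $r$ large. If $(t,x)\in E$ and $x\in\operatorname{supp}u$, then $t>\ell'|x|>\ell'r$, and so $x/t\in D$. Put
$$G_i=\psi(t)\chi_i(x/t)g(x),$$
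where $\psi$ is smooth, $\psi=0$ for $t\le\ell'r/2$, and $\psi=1$ for $t\ge\ell'r$. We have $X_i(x/t)=(\xi_i-x/t)/t$. Hence, on $E$,
$$\sum_iG_i^2=g^2,\qquad|X_iG_i|\le b\,|\chi_i(x/t)|\,|\nabla g|+C|g|/r,$$
with $C$ independent of $r$ and $u$.

Apply (3.4) with $T'=\ell'r/2$, and take the Euclidean norm over $i$. This gives
$$(\tau-C'/r)\|u\|\le b\,\|d_{\tau V}u\|.$$
By (1.1), $\Sigma(\tau V)\ge\tau^2/b^2$. Letting $\varepsilon\to0$ and $\ell'\to\ell$ yields $\Sigma(\tau V)\ge\tau^2\ell^2$.

**Upper bound.** We use the exponential weight argument of Agmon and Brooks [1, 4]. First, for $a\ge0$,
$$\int e^{2a|x|-2\tau V}dx<\infty\quad\Longrightarrow\quad\tau V(x)\ge a|x|-C\log(2+|x|).\tag{3.5}$$
Indeed, $|\nabla V|\le C\langle x\rangle^m$ for some $m\geq0$, so the exponent varies by $O(1)$ on the ball $B(x,\langle x\rangle^{-m})$.

Now let $0<a<a'<\Sigma(\tau V)^{1/2}$. Take a smooth $\eta$ that vanishes on a sufficiently large ball and equals $1$ near infinity. Put
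$$g_N=\eta\exp\big(a\min(|x|,2N-|x|)\big).$$
Since $e^{-\tau V}$ is bounded and $g_N$ decays exponentially, (1.1) and a cutoff give
$$a'\|g_N\|_\mu\le\|\nabla g_N\|_\mu\le a\|g_N\|_\mu+\|e^{a|x|}\nabla\eta\|_\mu.$$
So $\|g_N\|_\mu$ is bounded. Letting $N\to\infty$ and using (3.5), we get $a\le\tau\ell$. Hence $\Sigma(\tau V)\le\tau^2\ell^2$.

**The two formulas for $\ell$.** Let $m(s)=\min_{|x|=s}V$. Its Puiseux expansion shows that $m(s)/s$ and $m'(s)$ both tend to $\ell$. Choose a subanalytic curve $\gamma(s)$ of minimizers. The vector $\nabla V(\gamma)$ is radial and $\gamma\cdot\gamma'=s$, so $|\nabla V(\gamma(s))|=|m'(s)|$ for large $s$. Therefore $\liminf|\nabla V|\le\ell$.

Conversely, suppose $\{|\nabla V|\le L\}$ is unbounded. It then contains a subanalytic curve with $|\gamma(s)|=s$ for large $s$. By Puiseux expansion, $|\gamma'|\to1$. Thus $V(\gamma(s))\le(L+o(1))s$, and $\ell\le L$. This proves part 2.

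**The Poincaré inequality.** Suppose only that $e^{-2\tau V}$ is integrable. The proof of (3.5) did not use a lower bound on $V$, so $m(s)\ge-C\log(2+s)$. By Puiseux expansion, $V$ is bounded below. The kernel of $\Delta_{\tau V}$ is spanned by $e^{-\tau V}$, and the Poincaré inequality says that this simple eigenvalue is isolated. That is equivalent to $\Sigma(\tau V)>0$, hence to $\ell>0$. ∎

## 4. Proof of Theorem C

Since (C) is invariant under $V\mapsto\tau V$, we take $\tau=1$. From now on, $\chi\in C_c^\infty((-2,2))$ equals $1$ on $[-1,1]$.

**Sufficiency.** Assume (C), so that (F) holds. Fix $M$, and let $u$ be supported in $\{|x|>r\}$. By (1.5),
$$\int_{\mathbb R^n\setminus S_M}u^2\le C_1M^{-2}\big(\|d_Vu\|^2+\|u\|^2\big),$$
with $C_1$ independent of $M$. Proposition 2.2, with $\sigma=0$ and $\mathcal K=\mathcal L(V,S_M)$, gives
$$\int_{S_M}u^2\le o(1)\|d_Vu\|^2+\tfrac12\|u\|^2\qquad(r\to\infty).$$
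This inequality is trivial if $S_M$ is bounded. Adding the two and using (1.1), we get $\Sigma(V)\ge M^2/(2C_1)-1$. Let $M\to\infty$.

**Necessity.** Assume $\Sigma(V)=\infty$. If $f_V(x_j)$ were bounded along a sequence with $|x_j|\to\infty$, Taylor's formula would bound $\nabla V$ uniformly on the balls $B(x_j,1)$. Translates of one bump function would then contradict (1.1). So $f_V\to\infty$.

If $V$ is bounded below, Theorem B shows that every $S_M$ is bounded, and (C) holds.

Now let $n=2$, and suppose that $q\in\mathcal L(V,S_M)$ is bounded below. The map $x\mapsto V_x=P_x$ is semialgebraic. By curve selection, there is a semialgebraic curve $\gamma$ in $S_M$, tending to infinity, along which $V_x\to q$. After a rotation and a reparametrization, $\gamma(s)=(s,\beta(s))$ with $\beta(s)=o(s)$.

Put $\phi(s)=f_V(\gamma(s))$ and $\nu(s)=V(\gamma(s))$. Then $\phi\to\infty$ and $\nu=O(s)$. Puiseux expansions give, for some $\delta>0$,
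$$\beta'\to0,\qquad\phi'/\phi=O(1/s),\qquad\nu'=O(1),\qquad V_{\gamma(s)}-q=O(s^{-\delta})\ \text{ coefficientwise}.$$

We claim that $q$ does not depend on $y_1$. Fix $a\in\mathbb R$ and put $\tilde s=s+a/\phi(s)$. By definition,
$$V_{\gamma(\tilde s)}(y)=V_{\gamma(s)}\Big(\phi(s)\big(\gamma(\tilde s)-\gamma(s)\big)+\frac{\phi(s)}{\phi(\tilde s)}y\Big)-\big(\nu(\tilde s)-\nu(s)\big).$$
Letting $s\to\infty$ gives $q(y)=q(y_1+a,y_2)$. So $q(y)=p(y_2)$. The polynomial $p$ is nonconstant and bounded below, hence $p(z)\ge cz^2-C$ with $c>0$.

Use the coordinates $x_1$ and $z=\phi(x_1)(x_2-\beta(x_1))$. On the region $|x_1-j|\le2$, $|z|\le2j^{\delta/k}$, we have
$$V=\nu(j)+p(z)+O(1),\qquad dx\asymp\phi(j)^{-1}dx_1\,dz.$$
The function $g_j=\chi(x_1-j)\chi(j^{-\delta/k}z)$ is supported in this region. For some $m$, it satisfies $|\nabla g_j|\le C+Cj^m\mathbf 1_{|z|\ge j^{\delta/k}}$. The Gaussian decay of $e^{-2p}$ now gives
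$$\int|\nabla g_j|^2e^{-2V}\le C\,\frac{e^{-2\nu(j)}}{\phi(j)}\le C'\int g_j^2e^{-2V}.$$
By (1.1), $\Sigma(V)<\infty$, a contradiction. ∎

## 5. The Helffer–Nier conjecture and two examples

**Proof of Proposition D.** Write $a=1+x_1^2$, $s=ax_2$ and $p(s)=s^2+s^3$, and take $k=9$. Every sequence tending to infinity has a subsequence of one of two types.

- Suppose $s\to s_0\in\mathbb R$. Then $a\to\infty$, and $V(x+y/a)\to p(s_0+y_2)$ as polynomials in $y$. So $f_V\asymp a$, and the limiting polynomial is a cubic.
- Suppose $|s|\to\infty$. Put $m=|\nabla s|\ge a$. Then $|D^js|\le C|s|m$ for all $j\ge1$, so $|D^jV|\le C|s|^3m^j$. On the other hand, $|\nabla V|\asymp s^2m$. So $f_V\sim|\nabla V|\to\infty$, and the limiting polynomials are linear.

By Theorem A, $\Delta_{\tau V}$ has compact resolvent for every $\tau>0$.

For $K_V$, put $H=|v|^2/2+V(x)$ and
$$u_j(x,v)=\chi(x_1-5j)\,\chi(20H)\,\mathbf 1_{|s|<1/2}.$$
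For $|s|\le1/2$ we have $s^2/2\le p(s)\le3s^2/2$. So $\chi(20H)$ vanishes near $|s|=1/2$, and $u_j\in C_c^\infty(\mathbb R^4)$. The supports are disjoint, and $|v|\le1$ on them.

The transport part of $K_V$ annihilates $H$. Hence, on $|s|<1/2$,
$$K_Vu_j=v_1\chi'(x_1-5j)\chi(20H)+\chi(x_1-5j)\big(-\Delta_v+\tfrac14|v|^2-1\big)\chi(20H).$$
This is bounded uniformly in $j$. Since $dx=a^{-1}dx_1\,ds$, both $\|u_j\|^2$ and the measure of $\operatorname{supp}u_j$ are comparable to $j^{-2}$. The orthonormal sequence $u_j/\|u_j\|$ is therefore bounded in the graph norm of $K_V$. So $K_V$ does not have compact resolvent. ∎

**Example 5.1.** Li [12] asked for a criterion that applies to $V=x_1^4-2x_1^2x_2$. Along $(0,x_2)$ with $x_2\to-\infty$, we have $V=0$ and $P_x\to y_1^2/2$. By Theorem C the resolvent is *not* compact, contrary to what is stated in [12]. This agrees with the Weyl sequence constructed by Ben Said [3, Section 4].

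**Example 5.2.** The lower bound on $V$ in Theorem B(2) cannot be dropped. The following narrowing channel is modelled on the examples of Journé and Trépreau [11]. On $\mathbb R^3$ let
$$V(x,y,z)=Wx^2+ay+y^3,\qquad a=1+z^2,\qquad W=a^2\big(1+(a^2y)^6\big).$$
Since $|\partial_yW|\le6W^2$, we have
$$\partial_yV\ge a+3y^2-\tfrac32(\partial_xV)^2,\qquad|\partial_xV|\ge2|x|.$$
Thus $|\nabla V|\to\infty$.

Let $g_j=\chi(j^2y)\chi(z-j)$. On its support, $ay+y^3=O(1)$ and
$$\int e^{-2\tau V}dx\asymp W^{-1/2}\asymp j^{-2}\langle j^4y\rangle^{-3}.$$
Hence $\int g_j^2e^{-2\tau V}\asymp j^{-6}$. The derivative $\partial_yg_j=O(j^2)$ is supported where $|y|\asymp j^{-2}$, so $\int|\nabla g_j|^2e^{-2\tau V}=O(j^{-6})$. After a cutoff in $x$, (1.1) gives $\Sigma(\tau V)<\infty$ for every $\tau>0$.
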